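# White noise and the inviscid SQG family: a global flow at the endpoint and non-uniqueness near it

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nahmod, Pavlović, Staffilani and Totz constructed random solutions of the modified SQG equations that preserve white noise, for smoothing parameter $0<\delta\le1$. They left open the SQG equation itself ($\delta=0$) and the question of uniqueness. For $-1<\delta\le0$, which includes SQG, we construct a deterministic global flow preserving white noise. For small $\delta>0$ we show that uniqueness fails in their class of solutions, both in law and for almost every initial datum.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp|D|^{-1-\delta}\theta .$$
The case $\delta=1$ is the Euler equation and $\delta=0$ is SQG. We take $\theta=\sum\theta_ke^{ik\cdot x}$ real with mean zero, so all frequencies lie in $\mathbb Z^2\setminus\{0\}$. The equation reads
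$$\dot\theta_k=B_k(\theta):=\sum_{l+m=k}c(l,m)\theta_l\theta_m,\qquad c(l,m)=\tfrac12(l^\perp\!\cdot m)\big(|l|^{-1-\delta}-|m|^{-1-\delta}\big).$$

White noise is the centred Gaussian measure $\mu$ with $\mathbb E\,\theta_k\theta_l=\mathbf 1_{k+l=0}$. It is carried by $H^{-1-}=\bigcap_{s<-1}H^s$. Up to normalization, it is the measure of [NPST], where the unknown is $|D|^{-1}\theta$. Let $\Pi_N$ be the projection onto frequencies $|k|\le N$.

**Definition.** A *solution* on an interval $I\ni0$ is a path $\theta\in C(I;H^{-1-})$ such that
$$\theta_k(t)-\theta_k(0)=\lim_{N\to\infty}\int_0^tB_k(\Pi_N\theta(s))\,ds\qquad\text{for all }k,t.\tag{1}$$
A *white noise solution* is a random solution such that $\theta(t)$ has law $\mu$ for every $t$.

For $\delta>0$, white noise solutions are exactly the solutions considered in [NPST, FS]; see Section 2. For $-1<\delta\le0$, the variance of $B_k(\Pi_N\theta)$ diverges, so one has to integrate in time before removing the cutoff, as in [Ch, GJ].

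### Previous results

White noise solutions were constructed for $\delta=1$ by Albeverio and Cruzeiro [AC], and for $0<\delta\le1$ in [NPST], by Galerkin approximation. Flandoli [F] and Flandoli and Saal [FS] obtained stationary solutions with paths in $H^{-1-}$ as limits of point vortices. There are extensions to transport noise [LZ] and to $\mathbb R^2$ [Li].

All these results require $\delta>0$, and the obstruction at $\delta=0$ is noted in [NPST, FS, LZ, Li]. They give a process on an auxiliary probability space, which is not known to be a function of its initial value. Uniqueness is raised in [NPST] and called "a major open problem" in [FS].

Convex integration gives non-unique SQG solutions in other classes [BSV, HZZ, GR, BJN]. Those solutions are not distributed as white noise at all times.

### New results

**Theorem 1.** *Let $-1<\delta\le0$. There are a set $\Sigma\subset H^{-1-}$ of full $\mu$-measure and a measurable flow $(\Phi_t)_{t\in\mathbb R}$ on $\Sigma$, with $\Phi_{t+s}=\Phi_t\circ\Phi_s$, that preserves $\mu$. Every orbit $\theta(t)=\Phi_t\theta(0)$ is a solution, and for all $T$ it satisfies*
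$$\sum_k|k|^{-5}\sum_{l+m=k}|c(l,m)|\sup_{|t|\le T}\Big|\int_0^t\theta_l\theta_m\,ds\Big|<\infty.\tag{2}$$
*There is a sequence of such flows giving infinitely many distinct solutions for $\mu$-almost every datum.*

By (2), the nonlinearity does not depend on the regularization. One may replace $\Pi_N$ in (1) by any standard mollifier, and the convergence holds in $C([-T,T];H^{-5})$. No renormalization or rescaling of time is used.

For $\delta>0$, the renormalized energy
$$\mathcal H=\sum_k|k|^{-1-\delta}(|\theta_k|^2-1)$$
converges in $L^2(\mu)$. A *Galerkin limit* is a subsequential limit in law of the solutions of $\dot\theta=\Pi_NB(\Pi_N\theta)$ with initial law $\mu$. By [NPST] and a diagonal argument, Galerkin limits exist and are white noise solutions on $[0,\infty)$.

**Theorem 2.** *There is $\delta_0>0$ such that the following hold for $0<\delta\le\delta_0$.*

1. *There is a stationary white noise solution that is ergodic under time shifts.*
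2. *This solution does not conserve $\mathcal H$, whereas every Galerkin limit does. Their laws differ on every interval $[0,T]$ and are mutually singular on $[0,\infty)$. In particular, $\mu$-almost every datum has more than one solution.*
3. *The Liouville operator $\mathcal L=\sum_kB_k\,\partial/\partial\theta_k$, defined on smooth cylinder functions, is not essentially skew-adjoint in $L^2(\mu)$.*

The constant $\delta_0$ is small, so Theorem 2 does not cover the Euler equation. We do not claim that the flows of Theorem 1 are Galerkin limits.

Both proofs use the same feature of the equation. Each dyadic shell of frequencies $M\gg|k|$ contributes about $|k|^4M^{-2\delta}$ to the variance of $B_k$. The total is infinite for $\delta\le0$ and large for small $\delta>0$. A weak correlation among high modes can therefore exert a prescribed force on low modes.

Correcting low modes by high ones is the basic idea of convex integration; see especially [Ch]. To keep the law exactly Gaussian in Theorem 1, we combine it with approximation by conjugation [AK]. The proof of Theorem 2 uses creation and annihilation operators as in [GP], the Gaussian rotation argument of Maurey and Pisier [P], and the superposition principle [AT].

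## 2. Preliminaries

Write $\langle f,g\rangle=\sum f_kg_{-k}$ and $\|f\|^2=\langle f,f\rangle$. For a finite set $\Lambda=-\Lambda$, let $\mathcal E_\Lambda$ be the space of real trigonometric polynomials with frequencies in $\Lambda$, equipped with its standard Gaussian measure. Write $\mathcal E_N$ when $\Lambda=\{|k|\le N\}$. For dyadic $M\ge1$, put $S_M=\{M/2<|k|\le M\}$.

The norm of $L^p(\mu)$ is $\|\cdot\|_p$, and tensors carry the Hilbert–Schmidt norm. The adjoint of the gradient is $\nabla^*V=\langle\theta,V\rangle-\operatorname{div}V$. We use two standard inequalities for polynomials $f$ and $p\ge2$ [J, P]:

- Hypercontractivity: $\|f\|_p\le p^{(\deg f)/2}\|f\|_2$.
- The Gaussian Poincaré inequality: $\|f-\mathbb Ef\|_p\le C\sqrt p\,\|\nabla f\|_p$.

**The coefficients.** We have $c(l,m)=c(m,l)=c(-l,-m)$, and $c(l,m)=0$ when $l$ and $m$ are parallel. Also
$$c(l,m)+c(m,j)+c(j,l)=0\qquad\text{if }j+l+m=0.\tag{3}$$
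For $-1<\delta\le1$, $k=l+m$ and $|l|\le|m|$,
$$|c(l,m)|\le C|k|^2|m|^{-1}|l|^{-\delta}.\tag{4}$$
This follows from $|l^\perp\cdot m|\le|l||k|$, together with the mean value theorem when $|m|>2|k|$.

Define
$$s_k^\Lambda=\sum_{\substack{l+m=k\\ l,m\in\Lambda}}c(l,m)^2,\qquad Z_k^\Lambda(\theta)=\frac1{2s_k^\Lambda}\sum_{\substack{l+m=k\\ l,m\in\Lambda}}c(l,m)\theta_l\theta_m .$$
The $Z_k^\Lambda$ are centred and orthogonal, with $\mathbb E|Z_k^\Lambda|^2=1/(2s_k^\Lambda)$. For $|l|\ge2|k|$, Taylor expansion gives
$$c(l,k-l)=-\tfrac{1+\delta}2(l^\perp\!\cdot k)(l\cdot k)|l|^{-3-\delta}+O(|k|^3|l|^{-2-\delta}).$$
Summing over $0.6M\le|l|\le0.9M$, with $l$ at an angle in $[\pi/8,3\pi/8]$ from $k$, yields
$$s_k^{S_M}\ge c_0|k|^4M^{-2\delta}\qquad\text{if }M\ge C_0|k|.\tag{5}$$
The constants $c_0,C_0>0$ are uniform for $0\le\delta\le1$.

**The case $\delta>0$.** By (4), $B_k(\Pi_N\theta)$ is a martingale in $N$, bounded in $L^2(\mu)$ by $C_\delta|k|^2$. Its limit $B_k$ is the nonlinearity of [NPST]. For a process with marginals $\mu$, Doob's inequality and dominated convergence show that (1) is almost surely equivalent to
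$$\theta_k(t)=\theta_k(0)+\int_0^tB_k(\theta(s))\,ds.$$
Continuity in $H^{-1-}$ is then automatic. Indeed, differentiating $|\theta_k|^q$ gives $\mathbb E\sup_{[0,T]}|\theta_k|^q\le C_{q,T,\delta}|k|^2$ for every $q\ge2$. Hence $\mathbb E\sup_{[0,T]}|\theta_k|^2\le C|k|^{4/q}$.

## 3. Proof of Theorem 1

Here $-1<\delta\le0$. Then (4) gives, for either ordering of $l$ and $m$,
$$|c(l,m)|\le C|l+m|^2|l|^{-1-\delta}\le C|l+m|^2.\tag{6}$$
Write $[h]=\mathbb E\sup_{0\le t\le1}|h(t)|$. Let $\tau_z$ denote translation, so that $(\tau_zy)_l=e^{il\cdot z}y_l$.

Call a jointly continuous flow $\Phi$ on $\mathcal E_N$ *admissible* if it preserves the Gaussian measure and $\mathbb E\sup_{[0,1]}\|\Phi_tx\|<\infty$. For $x(t)=\Phi_tx$, with $x$ Gaussian, set
$$J_{l,m}(t)=\int_0^tx_lx_m\,ds,\qquad e_k(t)=x_k(t)-x_k(0)-\sum_{l+m=k}c(l,m)J_{l,m}(t).$$
Thus $e_k$ is the error in the $k$-th equation.

**Lemma 3.** *Let $\Phi$ be admissible on $\mathcal E_N$ and let $\varepsilon>0$. There are a dyadic $N'>N$, a vector $v\in\mathbb R^2$, and a measure-preserving diffeomorphism $T$ of $\mathcal E_{N'}$ with the following properties.*

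*Put $\Lambda=\{N<|l|\le N'\}$, and let $y\in\mathcal E_\Lambda$ be Gaussian and independent of $x$. Set $X(t)=T(x(t)+\tau_{tv}y)$, and let $J',e'$ be the quantities associated with $X$. Then:*

*(a) $\mathbb E\sup_{t\in\mathbb R}\|X(t)-x(t)-\tau_{tv}y\|\le\varepsilon$.*

*(b) $[e_k']\le\varepsilon$ for $|k|\le N$.*

*(c) For all $k$, $\ \sum_{l+m=k}|c(l,m)|\,[J'_{l,m}-J_{l,m}]\le\varepsilon|k|^2+\mathbf 1_{|k|\le N}[e_k]$.*

In particular, $X$ is an orbit of the admissible flow $T\circ(\Phi_t\times\tau_{tv})\circ T^{-1}$.

*Proof.* **Step 1: the required force.** The map $x\mapsto h^{-1}(\Phi_hx-x)-\Pi_NB(x)$ is integrable and centred. As $h\to0$, its time integral along $x(\cdot)$ converges to $(e_k)_{|k|\le N}$ in the norm $[\cdot]$, by dominated convergence.

The functions $\nabla^*V$ with $V\in C_c^\infty(\mathcal E_N;\mathcal E_N)$ are dense among centred $L^1$ functions, because a bounded function annihilating all of them has zero gradient. Fix a real orthonormal basis $(u_i)$ of $\mathcal E_N$. We can therefore choose $V_i\in C_c^\infty$ such that $F=\sum_iF^iu_i$, with $F^i=\nabla^*V_i$, satisfies
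$$\Big[e_k-\int_0^\cdot F_k(x(s))\,ds\Big]\le\varepsilon/2\qquad(|k|\le N).\tag{7}$$
From now on, constants may depend on $\delta$, $N$ and the $V_i$, but not on $N'$, $v$ or $k$.

**Step 2: the map $T$.** Put
$$\sigma^2=\sum_{|l|\le N'}|l|^{-2-2\delta}.$$
Since $\delta\le0$, we have $\sigma\to\infty$ as $N'\to\infty$. Summing (5) over shells gives $s_k:=s_k^\Lambda\ge\sigma^2/C$ for $|k|\le N$ and large $N'$.

Let $Z=(Z^\Lambda_k)_{|k|\le N}$. Define symmetric operators $A_i$ on $\mathcal E_\Lambda$ by $\langle A_iy,y\rangle=\langle u_i,Z(y)\rangle$. They are trace free, since $Z$ is centred. The operator $A(x)=\sum_iF^i(x)A_i$ is given by
$$(A(x)y)_m=\sum_{j\in\Lambda,\ 0<|m+j|\le N}F_{m+j}(x)\frac{c(m,j)}{2s_{m+j}}\,y_{-j},\qquad m\in\Lambda.\tag{8}$$

On $\mathcal E_N\oplus\mathcal E_\Lambda$ consider the vector field
$$W(x,y)=\Big(-\sum_i\langle A_iy,y\rangle V_i(x),\ A(x)y\Big).$$
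It is complete, since $A(\cdot)$ and the $V_i$ are bounded. Moreover,
$$\nabla^*W=-\sum_i\langle A_iy,y\rangle F^i(x)+\sum_iF^i(x)\langle A_iy,y\rangle=0.$$
Its time-one map $T$ therefore preserves the Gaussian measure exactly.

Define
$$\eta=\sigma^{-2}\Big(\sum_{l\in\Lambda}|l|^{-2-2\delta}|y_l|^2\Big)^{1/2},\qquad\zeta=\sigma^{-1}+\eta+\eta^2+\|Z(y)\|.$$
Both are invariant under translations of $y$, and $\|\zeta\|_4\le C/\sigma$. By (6), $\|A_iy\|\le C\eta$ and $\|A_i\|_{\rm op}\le C\sigma^{-2}$.

Let $(x^r,y^r)$, $0\le r\le1$, be the integral curve of $W$ starting at $(x,y)$. Gronwall's inequality gives $\|y^r-y\|\le C\eta$. Hence $|\langle A_iy^r,y^r\rangle|\le\|Z(y)\|+C\eta^2$, and so $\|x^r-x\|\le C\zeta$. Since $F$ is Lipschitz, it follows that $\|A(x^r)y^r-A(x)y\|\le C\zeta^2$.

Write $T(x+y)=x+y+\xi+w$ with $\xi\in\mathcal E_N$ and $w\in\mathcal E_\Lambda$, and put $w^0=A(x)y$. We have shown that
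$$\|\xi\|+\|w\|\le C\zeta,\qquad\|w-w^0\|\le C\zeta^2.\tag{9}$$
Since $\zeta$ is constant along $\tau_{tv}y$, the left side of (a) is at most $C/\sigma$.

**Step 3: expanding the products.** Write
$$X_lX_m=(x+y)_l(x+y)_m+y_lw^0_m+w^0_ly_m+r_{l,m}.\tag{10}$$
The remainder consists of $(\xi+w)_l(\xi+w)_m$, the terms
$$x_l(\xi+w)_m+y_l\xi_m+y_l(w-w^0)_m,$$
and these last three terms with $l$ and $m$ exchanged. By (6), (9) and Cauchy–Schwarz,
$$\sum_{l+m=k}|c(l,m)||r_{l,m}|\le C|k|^2\Big(\zeta^2+\zeta\|x\|+\zeta\sum_{|m|\le N}|y_{k-m}|+\sigma^2\eta\zeta^2\Big).$$
The expectation is at most $C|k|^2/\sigma$. By stationarity, the same bound holds at every time, for every $v$.

**Step 4: averaging.** Fix $N'$ and take $v=\lambda(1,\sqrt2)$. Evaluate (10) at $(x(t),\tau_{tv}y)$, with $k=l+m\ne0$.

Apart from $x_lx_m$ and $r_{l,m}$, the only terms free of $v$ come from the choice $j=l$ in (8) and from its mirror image. Every other term has the form $e^{itn\cdot v}h(t)$, where $n\in\mathbb Z^2\setminus\{0\}$, the function $h$ does not depend on $v$, and $\mathbb E\int_0^1|h|<\infty$.

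There are finitely many such terms. Their time integrals tend to zero in $[\cdot]$ as $\lambda\to\infty$, by the Riemann–Lebesgue lemma and dominated convergence. So, for large $\lambda$,
$$J'_{l,m}-J_{l,m}=\mathbf 1_{l,m\in\Lambda,\ |k|\le N}\,\frac{c(l,m)}{2s_k}\big(|y_l|^2+|y_m|^2\big)\int_0^\cdot F_k(x(s))\,ds+\rho_{l,m},$$
where $\sum_{l+m=k}|c(l,m)|[\rho_{l,m}]\le C|k|^2/\sigma$ for all $k$.

By independence and (7), the left side of (c) is at most $\mathbf 1_{|k|\le N}([e_k]+\varepsilon/2)+C|k|^2/\sigma$.

For $|k|\le N$ we also have
$$e_k'(t)=e_k(t)-\Gamma_k\int_0^tF_k(x(s))\,ds+\xi_k(t)-\xi_k(0)-\sum_{l+m=k}c(l,m)\rho_{l,m}(t),$$
where $\Gamma_k=s_k^{-1}\sum_{l+m=k;\ l,m\in\Lambda}c(l,m)^2|y_l|^2$. This variable has mean $1$ and, by (6), variance at most $C\sigma^{-2}$. Hence $[e_k']\le\varepsilon/2+C/\sigma$.

Choosing first $N'$ and then $\lambda$ large proves (a)–(c). ∎

### Iteration

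Let $\omega$ have law $\mu$. Start with an admissible flow $\Phi^0$ on $\mathcal E_{N_0}$ and put $x^0(t)=\Phi^0_t\Pi_{N_0}\omega$. Apply Lemma 3 repeatedly, with $y^n=(\Pi_{N_n}-\Pi_{N_{n-1}})\omega$ and tolerances $\varepsilon_1\le1/2$, $\varepsilon_{n+1}\le\varepsilon_n/2$. This gives admissible flows $\Phi^n$ and stationary orbits
$$x^n(t)=x^{n-1}(t)+\tau_{tv_n}y^n+d^n(t),\qquad\mathbb E\sup_{t\in\mathbb R}\|d^n(t)\|\le\varepsilon_n .$$

Once $\Phi^n$ is constructed, its continuity lets us choose $\varepsilon_{n+1}$ so small that, with probability at least $1-2^{-n}$,
$$\|\Phi_t^n(x^n(s)+z)-x^n(s+t)\|\le2^{-n}\quad\text{whenever }|s|,|t|\le n,\ \|z\|\le2^n\varepsilon_{n+1}.\tag{11}$$

Almost surely, $x^n$ converges in every $H^s$ with $s<-1$, uniformly on $\mathbb R$. The limit $\theta$ is continuous and stationary, and has marginals $\mu$.

**The equation.** Fix $k$, and let $n_k$ be the first index with $|k|\le N_{n_k}$. By (c), $\sum_{l+m=k}|c(l,m)|[J^{n_k}_{l,m}]\le C|k|^2$. Since $[x_k^n]\le C$ uniformly in $n$ and $k$, we get $[e_k^{n_k}]\le C|k|^2$. For $n>n_k$, (b) gives $[e_k^n]\le\varepsilon_n$. Using (c) again,
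$$\sum_{n\ge0}\ \sum_{l+m=k}|c(l,m)|\,[J_{l,m}^{n+1}-J_{l,m}^n]\le C|k|^2 .$$
We may therefore pass to the limit in the sum defining $e_k^n$. On $[0,1]$ this gives
$$\theta_k(t)-\theta_k(0)=\sum_{l+m=k}c(l,m)\int_0^t\theta_l\theta_m\,ds,\qquad\sum_{l+m=k}|c(l,m)|\Big[\int_0^\cdot\theta_l\theta_m\,ds\Big]\le C|k|^2.$$
Since $\sum|k|^{-3}<\infty$ and $\theta$ is stationary, (2) and (1) hold almost surely on all of $\mathbb R$.

**The flow property.** We have $\mathbb E\sup_s\|\Pi_{N_n}\theta(s)-x^n(s)\|\le2\varepsilon_{n+1}$. By Markov's inequality, (11) and Borel–Cantelli, almost surely
$$\theta(s+t)=\lim_n\Phi_t^n(\Pi_{N_n}\theta(s))\qquad\text{for all }s,t\in\mathbb R.$$
Let $\Sigma$ be the union of the trajectories having this property and the preceding ones. It is an analytic set of full measure. On $\Sigma$, the maps $\Phi_t=\lim_n\Phi_t^n\circ\Pi_{N_n}$ form the required flow.

**Infinitely many solutions.** For $j\ge1$, run the construction with $N_0=1$, $\Phi_t^0=\tau_{(jt,0)}$ and $\sum_n\varepsilon_n\le2^{-j}$. For $k=(1,0)$, the resulting flow $\Phi^{(j)}$ satisfies
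$$\int\sup_t\big|(\Phi_t^{(j)}\theta)_k-e^{ijt}\theta_k\big|\,d\mu(\theta)\le2^{1-j}.$$
For almost every $\theta$, the supremum is therefore less than $|\theta_k|$ for all large $j$. Any two such orbits, with indices $j\ne j'$, differ at time $\pi/|j-j'|$. This proves Theorem 1. ∎

## 4. A Poincaré-type inequality for the Liouville operator

Now let $0<\delta\le1/2$. Let $\mathcal C$ be the algebra of smooth real functions of finitely many modes whose derivatives of all orders grow at most polynomially. Write $\partial_k=\partial/\partial\theta_k$ and $\mathcal LG=\sum_kB_k\partial_kG$.

The Galerkin flows preserve $\mu$, so $\mathbb E\mathcal LG=0$. Since $\mathcal L$ is a derivation, it is antisymmetric on $\mathcal C$.

**Proposition 4.** *There is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$ and every centred polynomial $g$. There is $f\in L^2(\mu)$ with*
$$\mathbb E[gG]=\mathbb E[f\,\mathcal LG]\qquad(G\in\mathcal C).\tag{12}$$
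*Moreover, for all bounded $G\in\mathcal C$ and all $\lambda\ge1$,*
$$|\mathbb E[gG]|\le C_{g,\delta}\big(\lambda\|\mathcal LG\|_1+\lambda^{-1}\|G\|_\infty\big).\tag{13}$$

We construct $f$ shell by shell. The error in each shell is cancelled by a corrector spread over about $1/\delta$ higher shells, and orthogonality then gains a factor $\sqrt\delta$. To obtain (13), we carry this out in $L^p$ with $p$ of order $1/\delta$, so the dependence of constants on $p$ matters.

Set
$$L=\lceil1/\delta\rceil,\qquad R=2^L,\qquad p=12L.$$
Then $R^\delta\le4$. We take $\delta$ small enough that $R\ge C_0$. **In this section, $C$ denotes an absolute constant**, and $K,K_1,K_2,M,N,Q$ are dyadic.

Let $\mathcal F_N=\sigma(\theta_k:|k|\le N)$ and $\Delta_N=\mathbb E[\,\cdot\,|\mathcal F_N]-\mathbb E[\,\cdot\,|\mathcal F_{N/2}]$. Write $\deg_K$, $\nabla_K$ and $\nabla_K^*$ for the degree, the gradient and its adjoint in the variables of the shell $S_K$.

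**Lemma 5.** *Let $f$ and $U$ be polynomials with $\deg_K\le d$. Suppose $f$ takes values in a Euclidean space $\mathsf X$, and $U$ in $\mathsf X\otimes\mathcal E_{S_K}$. Then*
$$\|\nabla_Kf\|_p\le d\|f\|_p,\qquad\|\nabla_K^*U\|_p\le(d+1)\sqrt p\,\|U\|_p .$$
*If $f$ is real valued, then $\|\nabla_Kf\|_p\le Cd\,p^{-1/2}\|f\|_p$.*

*Proof.* Let $z$ denote the shell variables and let $z'$ be an independent copy. The operator $\mathcal R=\langle z',\nabla_z\rangle-\langle z,\nabla_{z'}\rangle$ generates measure-preserving rotations.

If $h$ has degree at most $d$ in $(z,z')$, then $t\mapsto e^{t\mathcal R}h$ is an $L^p$-valued trigonometric polynomial of degree at most $d$, with constant norm. Bernstein's inequality gives $\|\mathcal Rh\|_p\le d\|h\|_p$. Now use
$$\mathcal Rf=\langle\nabla_Kf,z'\rangle,\qquad\mathbb E_{z'}\mathcal R\langle U,z'\rangle=-\nabla_K^*U,$$
and integrate in $z'$ first. The ratio of the $L^p$ and $L^2$ norms of a centred Gaussian vector lies in $[1,\sqrt p]$. For a real Gaussian it is at least $\sqrt p/C$. ∎

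Call $V$ *$M$-adapted* if it is a polynomial map $\mathcal E_{M/R}\to\mathcal E_{M/R}$ with $\deg_KV\le2+\log_2(M/K)$ for all $K\le M/R$. Put
$$\|V\|_*=\sqrt p\,\Big\|\Big(\sum_k|k|^{-4}|V_k|^2\Big)^{1/2}\Big\|_p .$$

**Lemma 6.** *Let $V$ be $M$-adapted, and let $f=\sum_kV_kZ_{-k}$ with $Z=Z^{S_M}$. Then:*

*(a) $\mathbb E[\mathcal Lf\,|\,\mathcal F_{M/2}]=-\nabla^*V$.*

*(b) $\|f\|_p\le C\sqrt p\,M^\delta\|V\|_*$ and $\|\mathcal Lf\|_p\le C_\delta M^2\|V\|_*$.*

*(c) $\|\Delta_N\mathcal Lf\|_p\le CM^2\|V\|_*$ for every $N\ge M$.*

*Proof.* Wick's formula gives $\mathbb E[Z_{-k}B_j|\mathcal F_{M/2}]=\mathbf 1_{j=k}$. So, for every $\mathcal F_{M/2}$-measurable polynomial $G$,
$$\mathbb E[G\mathcal Lf]=-\mathbb E[f\mathcal LG]=-\mathbb E\sum_kV_k\partial_kG=-\mathbb E[G\,\nabla^*V].$$
This proves (a). The first bound in (b) follows by conditioning on $V$ and using (5) and hypercontractivity.

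For the remaining bounds, introduce the creation operators $b_k=\theta_k-\partial_{-k}$. Substitute $\theta_k=b_k+\partial_{-k}$ in $\mathcal L$ and symmetrize using (3). The term with three derivatives vanishes, and we obtain
$$\mathcal L=\sum_{l,m}c(l,m)\big(b_lb_m\partial_{l+m}-b_{l+m}\partial_l\partial_m\big).\tag{14}$$
Let $\mathcal L^{\le Q}$ be the part of this sum with $\min(|l|,|m|,|l+m|)\le Q$, and let $\mathcal L^{>Q}$ be the rest.

**Terms containing a low frequency.** Consider the block of (14) with $l\in S_{K_1}$, $m\in S_{K_2}$ and $l+m\in S_K$. By symmetry we may assume $K_1\le K_2$. The block equals
$$\nabla_{K_1}^*\nabla_{K_2}^*\,\mathbf c\,\nabla_K-\nabla_K^*\,\mathbf c^*\,\nabla_{K_1}\nabla_{K_2},$$
where $\mathbf c$ maps $(a_k)$ to $(c(l,m)a_{l+m})$. By (4), $\|\mathbf c\|_{\rm op}\le CK^2K_1^{1-\delta}/K_2$.

We have $\deg_Kf\le d_K:=2+\log_2^+(M/K)$ for every $K$. By Lemma 5, the block applied to $f$ has $L^p$ norm at most
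$$Cp\,d_Kd_{K_1}d_{K_2}\,K^2K_1^{1-\delta}K_2^{-1}\|f\|_p .$$
It vanishes unless $K\le2M$ and $K\le2K_2$.

For $Q\le2M$, the blocks of $\mathcal L^{\le Q}$ are of two kinds.

- If $K_2\le4K$, then $K_2\asymp K$ and $K_1\le4Q$. These blocks contribute at most $Cp\,d_Q^3MQ^{1-\delta}\|f\|_p$.
- If $K_2\ge8K$, then $K_1\ge K_2/2$ and $K\le Q$. Since $\sum_{K_2\ge K}K_2^{-\delta}\le CLK^{-\delta}$, these contribute at most $CpL\,d_Q^3Q^{2-\delta}\|f\|_p$.

Hence
$$\|\mathcal L^{\le Q}f\|_p\le CpL\,d_Q^3MQ^{1-\delta}\|f\|_p.$$
For $Q=2M$ the left side is $\|\mathcal Lf\|_p$, which completes (b). From now on take $Q=M/R$. Then
$$\|\mathcal L^{\le Q}f\|_p\le Cp^{3/2}L^42^{-L}M^2\|V\|_*\le CM^2\|V\|_*.\tag{15}$$

**Terms containing only high frequencies.** Fix a deterministic $v\in\mathcal E_Q$. Put $\nu_k=|k|^{-2}|v_k|$ and normalize so that $\|\nu\|_{\ell^2}=1$. Then $\|\nu\|_{\ell^1}\le CQ$. By (4) and (5),
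$$\langle v,Z\rangle=\sum_{j,h\in S_M}\alpha(j,h)\theta_j\theta_h,\qquad|\alpha(j,h)|\le CM^{\delta-1}\nu_{j+h},$$
with $\alpha$ symmetric.

Let $Y=\Delta_N\mathcal L^{>Q}\langle v,Z\rangle$. The second term of (14) does not contribute, because $\partial_l\partial_m\langle v,Z\rangle=0$ when $|l+m|>Q$. Thus
$$Y=2\sum\alpha(j,l+m)\,c(l,m)\,{:}\theta_j\theta_l\theta_m{:}$$
lies in the third Wiener chaos. The sum runs over $j,\,l+m\in S_M$ and $|l|,|m|>Q$, with the largest of $j,l,m$ in $S_N$.

In this range $\max(|l|,|m|)\ge N/4$. By (4),
$$|c(l,m)|\le CM^2N^{-1}Q^{-\delta}\le CM^{2-\delta}/N.$$
The kernel of $Y$ is therefore bounded by
$$C\frac MN\,\nu_{j+l+m}\,\mathbf 1_{|j|\le M}\mathbf 1_{|l|,|m|\le N}.$$
Its Hilbert–Schmidt norm is at most $CM^2$.

View the kernel as a matrix, with any one index against the other two. Its row sums are at most $CMN\|\nu\|_{\ell^1}$ and its column sums are at most $C(M/N)\|\nu\|_{\ell^1}$. By Schur's test, its operator norm is at most $CM^2/R$. Both norm bounds pass to the symmetrized kernel $\mathsf y$, written in real orthonormal coordinates.

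By the Wick product formula, $\|\nabla Y\|^2$ equals $18\|\mathsf y\|_{\rm HS}^2$ plus terms in the second and fourth chaos, with kernels $36\,\mathsf y\mathsf y^{T}$ and $9\,\mathsf y^{T}\mathsf y$. These kernels have Hilbert–Schmidt norm at most $C\|\mathsf y\|_{\rm op}\|\mathsf y\|_{\rm HS}\le CM^4/R$. Hypercontractivity in $L^{p/2}$ gives
$$\|\nabla Y\|_p^2\le CM^4(1+p^2/R)\le CM^4.$$
By the Gaussian Poincaré inequality, $\|Y\|_p\le C\sqrt p\,M^2$.

Finally, $\Delta_N\mathcal L^{>Q}$ commutes with multiplication by the components of $V$, and $Y$ is independent of $\mathcal F_Q$. Conditioning on $\mathcal F_Q$ gives $\|\Delta_N\mathcal L^{>Q}f\|_p\le CM^2\|V\|_*$. Together with (15) and $\|\Delta_N\|_{L^p\to L^p}\le2$, this proves (c). ∎

*Proof of Proposition 4.* Let $V=\nabla(\nabla^*\nabla)^{-1}g$. This is a polynomial vector field with $\nabla^*V=g$. Choose $M_0$ so large that $V$ is $M_0$-adapted, and set $V_{M_0}=V$.

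Write $\mathcal N_K=\nabla_K^*\nabla_K$. For $M,K\ge M_0$, define recursively
$$f_M=\langle V_M,Z^{S_M}\rangle,\qquad g_K=\sum_{M_0\le M\le K}\Delta_K\mathcal Lf_M,\qquad U_K=\nabla_K\mathcal N_K^{-1}g_K,$$
$$V_M=\frac1L\sum_{K\ge M_0,\ R\le M/K<R^2}U_K\qquad(M>M_0).$$
Since $\mathbb E[g_K|\mathcal F_{K/2}]=0$, the field $U_K$ is well defined and $\nabla^*U_K=g_K$.

**Degrees.** We check inductively that $V_M$ is $M$-adapted. The operator $\mathcal L$ raises the degree in each shell by at most two, and conditional expectations do not raise it. So $g_K$ and $U_K$ are $\mathcal F_K$-measurable polynomials with
$$\deg_{K'}\le4+\log_2(K/K')\qquad(K'\le K).$$
When $M\ge RK\ge4K$, this is at most $2+\log_2(M/K')$, as required.

**Norms.** The Hermite degrees of $g_K$ in the variables of $S_K$ lie in $\{1,2,3,4\}$. On such functions, $\mathcal N_K^{-1}$ is a fixed linear combination of the four $L^p$ contractions $e^{-t\mathcal N_K}$, $t=1,2,3,4$. The scalar case of Lemma 5 therefore gives
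$$\|U_K\|_*\le CK^{-2}\|g_K\|_p.$$
Here the factor $p^{-1/2}$ in Lemma 5 cancels the factor $\sqrt p$ in $\|\cdot\|_*$.

Put $a_M=M^{2\delta}\|V_M\|_*$. By Lemma 6(c),
$$\|U_K\|_*\le CK^{-2}\sum_{M\le K}M^{2-2\delta}a_M\le CK^{-2\delta}\max_{M\le K}a_M .$$
The fields $U_K$ take values in disjoint shells. So, by Minkowski's inequality in $L^{p/2}$, for $M>M_0$ we have
$$a_M\le\frac{M^{2\delta}}L\Big(\sum_{R\le M/K<R^2}\|U_K\|_*^2\Big)^{1/2}\le\frac{CR^{4\delta}}{\sqrt L}\max_{M'<M}a_{M'}\le C_1\sqrt\delta\,\max_{M'<M}a_{M'},$$
with $C_1$ absolute. Choose $\delta_0$ so that also $C_1\sqrt{\delta_0}\le1$. Then $a_M\le a_{M_0}$ for all $M$, and Lemma 6(b) gives
$$\|f_M\|_p\le C_{g,\delta}M^{-\delta},\qquad\|\mathcal Lf_M\|_p\le C_{g,\delta}M^2.\tag{16}$$

**Cancellation.** For $M>K$, Lemma 6(a) gives $\Delta_K\mathcal Lf_M=-\Delta_K\nabla^*V_M$. Consider the sum $\sum_M\Delta_K\mathcal Lf_M$, which has finitely many nonzero terms.

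- If $K<M_0$, only $M=M_0$ contributes, and the sum is $-\Delta_Kg$.
- If $K\ge M_0$, the terms with $M\le K$ add up to $g_K$. The $L$ terms with $R\le M/K<R^2$ each equal $-g_K/L$, and the others vanish. The sum is $0=-\Delta_Kg$.

Hence, for $G\in\mathcal C$,
$$\mathbb E[gG]=-\sum_M\mathbb E[G\,\mathcal Lf_M]=\sum_M\mathbb E[f_M\,\mathcal LG].\tag{17}$$
This is (12), with $f=\sum_Mf_M$.

**Truncation.** Fix a smooth function $\beta$ with $\beta(t)=t$ on $[-1,1]$, $|\beta|\le2$, and $\beta'$ compactly supported with values in $[0,1]$. Put $h_M=\lambda M^{-\delta/2}$ and $r_M=f_M-h_M\beta(f_M/h_M)$. By the chain rule,
$$|\mathcal Lr_M|\le\mathbf 1_{|f_M|>h_M}|\mathcal Lf_M|.$$
Using (16) and $\delta p\ge12$, we get
$$\|\mathcal Lr_M\|_1\le\|\mathcal Lf_M\|_2\big(\|f_M\|_p/h_M\big)^{p/2}\le C_{g,\delta}\,\lambda^{-1}M^{-1}.$$
By antisymmetry,
$$|\mathbb E[f_M\mathcal LG]|\le2h_M\|\mathcal LG\|_1+\|\mathcal Lr_M\|_1\|G\|_\infty.$$
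Summing over dyadic $M$ in (17) proves (13). ∎

## 5. Proof of Theorem 2

We use the following result.

**Superposition principle** [AT, Theorem 7.1]. *Let $b$ be a Borel vector field on $\mathbb R^{\mathbb N}$. Let $(m_t)_{t\in[0,1]}$ be a weakly continuous curve of probability measures with $\int_0^1\!\int|b^i|\,dm_t\,dt<\infty$ for each $i$. Suppose that*
$$\frac d{dt}\int G\,dm_t=\int b\cdot\nabla G\,dm_t$$
*for all bounded smooth cylinder functions $G$ with bounded derivatives. Then there is a probability measure on coordinatewise absolutely continuous solutions of $\dot\gamma=b(\gamma)$ whose time marginals are $m_t$.*

Let $0<\delta\le\delta_0$.

**Lemma 7.** *Let $\psi$ be a Borel function. Suppose that, for every white noise solution on $[0,1]$ and every $t$, we have $\psi(\theta(t))=\psi(\theta(0))$ almost surely. Then $\psi$ is constant $\mu$-almost everywhere.*

*Proof.* Replacing $\psi$ by $\tanh\psi$, we may assume $|\psi|\le1$.

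Let $\phi\in L^\infty(\mu)$, with $|\phi|\le1$, annihilate $(1+\mathcal L)\mathcal C$. Then $\mathbb E\phi=0$, so $\rho_t^\pm=1\pm e^{-t}\phi$ are probability densities. They satisfy
$$\frac d{dt}\mathbb E[\rho_t^\pm G]=\mathbb E[\rho_t^\pm\mathcal LG]\qquad(G\in\mathcal C).$$
The superposition principle gives path measures $P^\pm$ with marginals $\rho_t^\pm\mu$.

The average $(P^++P^-)/2$ has marginals $\mu$, so by Section 2 it is the law of a white noise solution. Therefore $\psi$ is conserved under $P^+$. This gives $\mathbb E[\rho_1^+\psi]=\mathbb E[\rho_0^+\psi]$, that is, $\mathbb E[\phi\psi]=0$.

By Hahn–Banach, there are $G_n\in\mathcal C$ with
$$G_n+\mathcal LG_n=\psi+q_n,\qquad\|q_n\|_1\to0.$$
Along any white noise solution, the chain rule and the conservation of $\psi$ give
$$e\,(G_n-\psi)(\theta(1))=(G_n-\psi)(\theta(0))+\int_0^1e^tq_n(\theta(t))\,dt .$$
Taking $L^1$ norms yields $\|G_n-\psi\|_1\le\|q_n\|_1$. Hence $G_n\to\psi$ and $\mathcal LG_n\to0$ in $L^1$.

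The same two limits hold for $\beta(G_n)$, which is bounded by $2$. Apply (13) to $\beta(G_n)$, let $n\to\infty$, and then let $\lambda\to\infty$. We get $\mathbb E[g\psi]=0$ for every centred polynomial $g$, so $\psi$ is constant. ∎

**Proof of part 1.** Let $P$ be the law of a white noise solution on $[0,1]$, and let $t\in(0,1]$. The functions $\psi\in L^2(\mu)$ with $\psi(\theta(t))=\psi(\theta(0))$ $P$-almost surely form a closed subspace. By Lemma 7, the intersection of all these subspaces consists of the constants. Since $L^2(\mu)$ is separable, some countable family $(P_n,t_n)_{n\ge1}$ has the same intersection.

Draw independent indices $(n_i)_{i\in\mathbb Z}$ with $\mathbb P(n_i=n)=2^{-n}$. Given the indices, form a Markov chain of path segments as follows. The $i$-th segment has length $t_{n_i}$ and is drawn from $P_{n_i}$, conditioned to start at the endpoint of the previous segment. Every $P_n$ has marginals $\mu$, so Kolmogorov's theorem gives a two-sided chain in which, given the indices, every endpoint has law $\mu$.

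The pairs (index, segment) form a stationary Markov chain, whose transition law depends only on the current endpoint. A bounded harmonic function of this chain is therefore a function $\psi$ of the endpoint. By stationarity, it is almost surely constant along the chain. So $\psi$ is conserved under every $(P_n,t_n)$, and is constant. Thus the chain is ergodic.

Its suspension flow, with roof function $t_{n_0}$, is then also ergodic. Concatenating the segments gives a stationary ergodic process $\theta^{\rm erg}$. Given the indices and the position of the time origin, this process is a white noise solution. Hence it is one unconditionally.

**Proof of part 2.** The $N$-th Galerkin flow preserves $\mu$ and conserves
$$\mathcal H_N=\sum_{|k|\le N}|k|^{-1-\delta}(|\theta_k|^2-1).$$
Along it, therefore, $\mathbb E|\mathcal H_K(\theta(t))-\mathcal H_K(\theta(0))|\le2\|\mathcal H_N-\mathcal H_K\|_1$. Let $N\to\infty$, using Fatou's lemma, and then let $K\to\infty$. This shows that every Galerkin limit satisfies $\mathcal H(\theta(t))=\mathcal H(\theta(0))$ almost surely, for each $t$.

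The law of $\mathcal H$ has no atoms, since $\mathcal H$ is the sum of an exponential variable and an independent remainder. Consider
$$\lim_{T\to\infty}\frac1T\int_0^T\mathcal H(\theta(t))\,dt .$$
For a Galerkin limit, this equals $\mathcal H(\theta(0))$, which is almost surely nonzero. For $\theta^{\rm erg}$, it is almost surely zero by Birkhoff's theorem. The two laws are therefore mutually singular on $[0,\infty)$.

Both have initial law $\mu$. Their conditional laws given $\theta(0)$ are thus mutually singular for almost every datum, and both are carried by solutions.

If $\theta^{\rm erg}$ conserved $\mathcal H$ on some interval $[0,T]$, then by stationarity it would do so for all time, which is false. Hence the laws also differ on every $[0,T]$.

**Proof of part 3.** Let $G\in\mathcal C$. For large $N$, $\mathbb E[\mathcal LG|\mathcal F_N]$ is the derivative of $G$ along the $N$-th Galerkin flow. Hence $\mathbb E[\mathcal H_N\mathcal LG]=0$. Letting $N\to\infty$ shows that $\mathcal H\in\ker\mathcal L^*$.

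If $\mathcal L$ were essentially skew-adjoint, there would be $G_n\in\mathcal C$ with $G_n\to\mathcal H$ and $\mathcal LG_n\to0$ in $L^2$. Then (12), with $g=\mathcal H_1$, would give $0=\mathbb E[\mathcal H_1\mathcal H]=\mathbb E\mathcal H_1^2$. This is a contradiction. ∎

## References

[AC] S. Albeverio, A. B. Cruzeiro, *Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids*, Comm. Math. Phys. 129 (1990).

[AK] D. V. Anosov, A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[AT] L. Ambrosio, D. Trevisan, *Well-posedness of Lagrangian flows and continuity equations in metric measure spaces*, Anal. PDE 7 (2014).

[BJN] E. Bruè, R. Jin, Q.-H. Nguyen, *Flexibility for the SQG equation with an $L^{4/3+}$ active scalar*, arXiv:2608.16641.

[BSV] T. Buckmaster, S. Shkoller, V. Vicol, *Nonuniqueness of weak solutions to the SQG equation*, arXiv:1610.00676.

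[Ch] M. Christ, *Nonuniqueness of weak solutions of the nonlinear Schrödinger equation*, preprint (2005).

[F] F. Flandoli, *Weak vorticity formulation of 2D Euler equations with white noise initial condition*, arXiv:1707.08068.

[FS] F. Flandoli, M. Saal, *mSQG equations in distributional spaces and point vortex approximation*, arXiv:1812.05361.

[GJ] M. Gubinelli, M. Jara, *Regularization by noise and stochastic Burgers equations*, Stoch. PDE Anal. Comput. 1 (2013).

[GP] M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).

[GR] N. Gismondi, A. F. Radu, *Intermittent solutions of the stationary 2D surface quasi-geostrophic equation*, arXiv:2510.16583.

[HZZ] M. Hofmanová, R. Zhu, X. Zhu, *A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity*, arXiv:2205.13378.

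[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press (1997).

[Li] S. Liang, *On white noise solutions of mSQG equations on $\mathbb R^2$*, arXiv:2203.04655.

[LZ] D. Luo, R. Zhu, *Stochastic mSQG equations with multiplicative transport noises: white noise solutions and scaling limit*, arXiv:2004.06927.

[NPST] A. Nahmod, N. Pavlović, G. Staffilani, N. Totz, *Global flows with invariant measures for the inviscid modified SQG equations*, arXiv:1705.01890.

[P] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206 (1986).
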